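\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Central zeros of Dirichlet $L$-functions]{Multiple central zeros and simultaneous nonvanishing of Dirichlet $L$-functions without exceptional characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ be a large prime. We prove unconditionally that $L(s,\chi)$ has at most a simple zero at $s=1/2$ for at least $8/9-o(1)$ of the characters modulo $q$. We give an explicit bound for every order of vanishing, and deduce that the average order is less than $0.63$. For a fixed primitive character $\psi$ we also show that $L(1/2,\chi)L(1/2,\chi\psi)\neq0$ for at least $1/9-o(1)$ of the characters. These are unconditional counterparts of two theorems that Bui, Pratt and Zaharescu derived from the existence of an exceptional character. The main tool is a bound for bilinear forms with Kloosterman sums over intervals of length $q^{1-\delta}$.
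\end{abstract}

\maketitle

\section{Introduction}

An $L$-function is expected to vanish at its central point only for an arithmetic reason, and no such reason is known for Dirichlet $L$-functions. Let $q$ be a large prime, and for a primitive character $\chi$ modulo $q$ put
\[
r(\chi)=\operatorname{ord}_{s=1/2}L(s,\chi).
\]
Conjecturally $r(\chi)$ is always zero. On the Generalized Riemann Hypothesis (GRH), Murty \cite{Mu} showed that its average is at most $1/2+o(1)$. This gives $r(\chi)=0$ for at least half of the characters, and $r(\chi)\le1$ for at least three quarters of them.

Unconditionally, Iwaniec and Sarnak \cite{IS} proved that $r(\chi)=0$ for a third of the characters. Work of Bui \cite{B}, Khan and Ngo \cite{KN}, and Khan, Mili\'cevi\'c and Ngo \cite{KMN} raised this to $5/13$; see \cite{DP} for general moduli. Central derivatives were studied by Michel and VanderKam \cite{MV} and by Bui and Milinovich \cite{BM}. The latter obtained $L'(1/2,\chi)\ne0$, and hence $r(\chi)\le1$, for a proportion $0.7544$, and $L^{(k)}(1/2,\chi)\neq0$ for a proportion $1-O(k^{-2})$. A positive proportion of simultaneous nonvanishing is known for three twists by characters modulo $q$ \cite{Z}, and on GRH for four twists of small conductor (see \cite{BFM}).

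Bui, Pratt and Zaharescu \cite{BPZ} considered a real character $\psi$ modulo $D$ with $L(1,\psi)\ll(\log D)^{-25-\eps}$, and primes $D^{300}\le q\le D^{O(1)}$. The proof of their first theorem gives
\begin{equation}\label{product}
L(\tfrac12,\chi)L(\tfrac12,\chi\psi)\neq0
\end{equation}
for half of the characters, and their second theorem gives $r(\chi)\le1$ for almost all of them. \v Cech and Matom\"aki \cite{CM} then obtained \eqref{product} for almost all $\chi$ under the same hypothesis. The recent exclusion of Landau-Siegel zeros \cite{O2} (see also \cite{Ba}) implies that $L(1,\psi)\gg1/\log D$, so this hypothesis fails for all large $D$. We ask how much of the two conclusions can be proved without it.

Let $P_j$ be the $j$th Legendre polynomial, and define
\[
C_k=1+\sum_{j=0}^{k-1}(2j+1)\int_1^2P_j(u)^2\,du.
\]
Thus $C_1=2$, $C_2=9$, $C_3=125/2$, $C_4=1135/2$ and $C_5>5900$. Since $P_j(u)\ge u^j$ for $u\ge1$, we have $C_k\ge2^{2k-1}$.

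\begin{theorem}\label{thm1}
Fix $k\ge1$. As $q\to\infty$ through the primes,
\[
\frac1{\phi(q)}\ \sideset{}{^*}\sum_{\substack{\chi\,(\mathrm{mod}\ q)\\ r(\chi)\ge k}}1\le\frac1{C_k}+o(1),
\]
where the star restricts the sum to primitive characters. In particular, $L(s,\chi)$ has at most a simple zero at $s=1/2$ for at least $8/9-o(1)$ of the characters.
\end{theorem}

The proportion $8/9$ exceeds the value $3/4$ that Murty's bound gives on GRH. If $L(1/2,\chi)\ne0$, then the functional equation gives $2\re (L'/L)(1/2,\chi)=-\log q+O(1)$. So we also have $L'(1/2,\chi)\neq0$ for $8/9-o(1)$ of the characters, in place of $0.7544$. The case $k=1$ is the stated conclusion of \cite[Theorem 1.1]{BPZ}, with no hypothesis.

\begin{corollary}\label{cor}
For every sufficiently large prime $q$, the Dedekind zeta function of $\Q(e^{2\pi i/q})$ vanishes at $s=1/2$ to order
\[
\sideset{}{^*}\sum_{\chi\,(\mathrm{mod}\ q)}r(\chi)<0.63\,q.
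\]
\end{corollary}

Our second theorem concerns the product \eqref{product}.

\begin{theorem}\label{thm2}
Fix $0<\lambda<2/7$ and $1/2\le\sigma_0<1$. Let $\psi$ be a primitive character of conductor $1<D\le q^\lambda$ such that
\begin{equation}\label{box}
L(s,\psi)\ne0\qquad\text{for }\re s>\sigma_0,\ |\operatorname{Im}s|\le1.
\end{equation}
Then, uniformly in $\psi$, as $q\to\infty$ through the primes,
\[
\frac1{\phi(q)}\ \sideset{}{^*}\sum_{\substack{\chi\,(\mathrm{mod}\ q)\\ L(1/2,\chi)L(1/2,\chi\psi)\ne0}}1\ge\Big(\frac{2-7\lambda}{6-9\lambda}\Big)^2-o(1).
\]
\end{theorem}

A fixed $\psi$ satisfies \eqref{box} for some $\sigma_0$, since $L(s,\psi)\ne0$ for $\re s\ge1$. Letting $\lambda\to0$ then gives the proportion $1/9-o(1)$. The preprint \cite{O1} proves that no Dirichlet $L$-function vanishes in $\re s>7/8$. By that result every $\psi$ satisfies \eqref{box}, and the proportion exceeds $0.109$ for all large $q\ge D^{300}$. Our proofs use neither \cite{O1} nor \cite{O2}.

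These results do not reach the conditional proportions of \cite{BPZ} for simple zeros or for the product, and we do not prove that $r(\chi)=0$ for almost all $\chi$.

Both theorems use the two-piece mollifier of \cite{MV}. The lengths of its two pieces could have product $q^{5/8-\eps}$ in \cite{KMN}. The following estimate for the Kloosterman sums $S(a,b;q)$ allows $q^{1-\eps}$.

\begin{theorem}\label{thm3}
Fix $0<\delta<1$. For $q\nmid c$ and complex sequences $(\alpha_m)$, $(\beta_n)$,
\[
\sum_{m,n\le q^{1-\delta}}\alpha_m\beta_nS(1,cn\overline m;q)\ll_\delta q^{1-\delta^2/40}\|\alpha\|_2\|\beta\|_2.
\]
\end{theorem}

Plancherel's identity gives the bound $q\|\alpha\|_2\|\beta\|_2$. To improve on it, we show that one large singular value of the matrix forces many others, and compare this with the trace of a high power. Playing multiplicity against a trace is an idea of Sarnak and Xue \cite{SX}. For the different kernel $S(m,n;q)$, Shkredov \cite{Sh} and Pascadi \cite{P} obtain bilinear bounds through the group $\mathrm{SL}_2$. Here the multiplicity comes from the dilations $(m,n)\mapsto(pm,pn)$, and the trace is estimated by a criterion for square-root cancellation proved in the Appendix.

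\section{Setup}

We fix a parity. The symbols $\E$ and $\PP$ denote the average and the proportion over primitive characters modulo $q$ of that parity, and we prove the results for each parity separately. Put $\LL=\log q$ and $e(x)=e^{2\pi ix}$. The letter $\eps$ denotes an arbitrarily small positive number, and $\eta$ a positive number depending only on the fixed data.

Call a pair $(\psi,w)$ \emph{admissible} if, for some fixed $0\le\lambda<1/2$, the character $\psi$ is primitive of conductor $D\le q^\lambda$, and $w$ is a fixed real smooth function with compact support in $(-1,1/2-\lambda)$. The trivial character, with $D=1$, is allowed. Write $w[m]=w(\log m/\LL)$ and
\[
F(z)=L(s,\chi\psi)\sum_{m\ge1}\frac{\mu(m)\chi\psi(m)w[m]}{m^s},\qquad s=\frac12+\frac z{\LL}.
\]
We also put $F^*(z)=\overline{F(\bar z)}$.

We work with real parts of linear combinations of the derivatives of $F$, giving each derivative its own weight $w$. By the functional equation, $2\re F(0)$ is the central value times the two-piece mollifier of \cite{MV}. For complex $G_1,G_2$ we have
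\begin{equation}\label{real}
2\re G_1\re G_2=\re(G_1\overline{G_2})+\re(G_1G_2),
\end{equation}
so two kinds of second moment are needed. The first kind is classical, and the second requires Theorem \ref{thm3}.

If $\xi$ is primitive modulo $N$ and $\xi(-1)=(-1)^{\mathfrak b}$ with $\mathfrak b\in\{0,1\}$, then
\[
\Lambda(s,\xi):=\Big(\frac N\pi\Big)^{s/2}\Gamma\Big(\frac{s+\mathfrak b}2\Big)L(s,\xi)=\epsilon(\xi)\Lambda(1-s,\bar\xi),\qquad \epsilon(\xi)=\frac{\tau(\xi)}{i^{\mathfrak b}\sqrt N}.
\]
We have $\epsilon(\bar\xi)=\overline{\epsilon(\xi)}$. The multiplicativity of Gauss sums gives
\begin{equation}\label{root}
\epsilon(\chi\psi)=c_\psi\,\chi(D)\tau(\chi)q^{-1/2},
\end{equation}
where $|c_\psi|=1$ and $c_\psi$ depends on $\chi$ only through its parity.

\section{Various lemmas}

\begin{lemma}[Orthogonality]\label{ortho}
Fix $\delta>0$ and let $1\le D\le q^{1/2}$ be an integer. If $c(u,v)\ll q^\eps(uv)^{-1/2}$, then
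\[
\E\sum_{uv\le q^{2-\delta}}c(u,v)\chi(Du)\bar\chi(v)=\sum_{\substack{uv\le q^{2-\delta}\\ Du=v}}c(u,v)+O(q^{-\eta}).
\]
\end{lemma}

\begin{proof}
Terms with $q\mid uv$ vanish on the left and do not occur on the right. For the others,
\[
\E\,\chi(Du)\bar\chi(v)=\mathbf 1_{Du\equiv v}\pm\mathbf 1_{Du\equiv-v}+O(1/q),
\]
and the error contributes $O(q^{-\delta/2+\eps})$.

Now count the solutions of either congruence with $Du\ne v$, $U\le u<2U$ and $V\le v<2V$. They lie in a lattice of covolume $q$. If the box $[-2U,2U]\times[-2V,2V]$ contains two independent lattice points, it contains $O(UV/q)$ lattice points in all. Otherwise the solutions are multiples of one solution $(u_0,v_0)$. This satisfies $\max(Du_0,v_0)\ge q/2$, so their number is $\ll(UV/u_0v_0)^{1/2}\ll(UVD/q)^{1/2}$. The total contribution is $\ll q^{\eps}(q^{-\delta/2}+q^{-1/4})$.
\end{proof}

\begin{lemma}[Approximate functional equation]\label{afe}
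Let $\xi_1,\xi_2$ be primitive, with conductors $N_1,N_2>1$ and parities $\mathfrak b_1,\mathfrak b_2$. Let $N=\sqrt{N_1N_2}/\pi$, $Y>0$ and $|\alpha|,|\beta|\le1/10$. For an even polynomial $G$ with $G(0)=1$, put
\[
V_\pm(x)=\frac1{2\pi i}\int_{(1)}G(s)g_\pm(s)x^{-s}\frac{ds}s,\quad
g_\pm(s)=\frac{\Gamma\big(\frac{1/2\pm\alpha+\mathfrak b_1+s}2\big)\Gamma\big(\frac{1/2\pm\beta+\mathfrak b_2+s}2\big)}{\Gamma\big(\frac{1/2+\alpha+\mathfrak b_1}2\big)\Gamma\big(\frac{1/2+\beta+\mathfrak b_2}2\big)}.
\]
Then $L(\frac12+\alpha,\xi_1)L(\frac12+\beta,\xi_2)$ equals
\[
\sum_{a,b}\frac{\xi_1(a)\xi_2(b)}{a^{1/2+\alpha}b^{1/2+\beta}}V_+\Big(\frac{ab}Y\Big)
+\frac{\epsilon(\xi_1)\epsilon(\xi_2)}{(N_1/\pi)^{\alpha}(N_2/\pi)^{\beta}}\sum_{a,b}\frac{\bar\xi_1(a)\bar\xi_2(b)}{a^{1/2-\alpha}b^{1/2-\beta}}V_-\Big(\frac{abY}{N^2}\Big).
\]
Moreover $V_\pm(x)\ll_A(1+x)^{-A}$ and $V_+(x)=1+O(x^{1/3})$, with constants linear in the size of the coefficients of $G$.
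\end{lemma}

\begin{proof}
Integrate $\Lambda(\frac12+\alpha+s,\xi_1)\Lambda(\frac12+\beta+s,\xi_2)(Y/N)^sG(s)/s$ on $\re s=1$, move to $\re s=-1$, and apply the functional equations. The bounds for $V_\pm$ follow by moving their contours to $\re s=A$ or $\re s=-1/3$.
\end{proof}

Write $\zeta_D(s)$ for the $L$-function of the principal character modulo $D$.

\begin{lemma}\label{near1}
For every Dirichlet character $\omega$ and $\re u\ge1$,
\begin{equation}\label{dom}
|u|^{-2}\ll\bigg|\frac{L(1+u/\LL,\omega)}{L(1+1/\LL,\omega)}\bigg|\ll|u|^2.
\end{equation}
For $D\le q$, for $\psi$ as in Theorem \ref{thm2}, and uniformly for $u$ in a compact subset of $\C^\times$,
\begin{equation}\label{asym}
\zeta_D(1+u/\LL)\sim\frac{\phi(D)\LL}{Du},\qquad L(1+u/\LL,\psi)\sim L(1,\psi).
\end{equation}
\end{lemma}

\begin{proof}
By Mertens' estimates, the logarithm of the ratio in \eqref{dom} has modulus at most
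\[
\sum_pp^{-1-1/\LL}\min\Big(2,\frac{|u-1|\log p}{\LL}\Big)+O(1)\le2\log|u|+O(1).
\]
The first part of \eqref{asym} follows from $\sum_{p\mid D}(\log p)/p\ll\log\LL$.

For the second, let $\rho=(1-\sigma_0)/4$ and consider discs centred at $1+\rho$. There is no zero in the open disc of radius $5\rho$. On the disc of radius $\rho/2$ we have $\log L(s,\psi)\ll1$, and on the disc of radius $4\rho$ the Borel-Carath\'eodory theorem gives $\log L(s,\psi)\ll\log D$. The three circles theorem gives the bound $O((\log D)^{2/3})$ on the disc of radius $2\rho$. Hence $(L'/L)(s,\psi)\ll\LL^{2/3}$ for $|s-1|\le\rho/2$, which suffices.
\end{proof}

\section{Main proposition and deduction of the main results}

\begin{proposition}\label{main}
Let $F_1,F_2$ be attached to admissible pairs $(\psi_1,w_1)$, $(\psi_2,w_2)$.
\begin{enumerate}
\item[(i)] For $|z_1|,|z_2|\le\LL^{1/3}$,
\begin{align}
\E F_1(z_1)&=w_1(0)+O(q^{-\eta}),\label{first}\\
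\E F_1(z_1)F_2(z_2)&=w_1(0)w_2(0)+O(q^{-\eta}).\label{square}
\end{align}
\item[(ii)] Suppose that $\psi_1=\psi_2$ has conductor $D$, and let $\kappa=\log(qD)/\LL$. Uniformly for bounded $z_1,z_2$, the mean $\E F_1(z_1)F_2^*(z_2)$ equals
\[
w_1(0)w_2(0)+\int_0^\infty\!\!\int_0^\kappa w_1'(x)w_2'(x)e^{-(z_1+z_2)(x+y)}\,dy\,dx+o(1).
\]
\item[(iii)] If $\psi_1=\psi$ is as in Theorem \ref{thm2} and $\psi_2$ is trivial, then
\[
\E F_1(0)F_2^*(0)=w_1(0)w_2(0)+o(1).
\]
\item[(iv)] Suppose that $\psi_1$ is trivial and $w_1=1$ on $[0,1/4]$. There is a constant $C\ge1$ such that, for $1\le R\le\LL^{1/3}$ and $|z|\le R$,
\[
\E|F_1(z)|^2\ll e^{CR},\qquad \E|F_1(R)-1|^2\ll e^{-R/2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $0\le j<k$, let $F_j$ be attached to the trivial character and a weight $w_j$ supported in $(-1,1/2)$. The combination
\[
\mathcal G=\sum_{j<k}(-1)^jF_j^{(j)}(0)
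\]
vanishes whenever $r(\chi)\ge k$. Put
\[
Q(x,y)=-\sum_{j<k}w_j'(x)(x+y)^j.
\]
Cauchy's formula allows us to differentiate (i) and (ii). With \eqref{real}, this gives
\[
\E\re\mathcal G=I+o(1),\qquad\E(\re\mathcal G)^2=I^2+\tfrac12J+o(1),
\]
where
\[
I=w_0(0)=\int_0^{1/2}Q(x,-x)\,dx,\qquad J=\int_0^{1/2}\!\!\int_0^1Q(x,y)^2\,dy\,dx.
\]

Every real polynomial in $y$ of degree less than $k$, with coefficients in $C_c^\infty(0,1/2)$, occurs as $Q$ on $x\ge0$. Indeed, expanding it in powers of $x+y$ determines the $w_j$ on $x\geq0$, and they extend smoothly to the left. The polynomials $E_j(y)=\sqrt{2j+1}\,P_j(2y-1)$ are orthonormal on $[0,1]$. We choose
\[
Q(x,y)=\omega(x)\sum_{j<k}E_j(-x)E_j(y),
\]
with $\omega\in C_c^\infty(0,1/2)$ and $0\le\omega\le1$. As $\omega$ approaches the indicator function of $(0,1/2)$, both $I$ and $J$ tend to
\[
\sum_{j<k}\int_0^{1/2}E_j(-x)^2\,dx=\frac{C_k-1}2.
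\]
By the Cauchy-Schwarz inequality, $\PP(r(\chi)<k)\ge I^2/(I^2+J/2)-o(1)$, and this fraction can be made arbitrarily close to $1-1/C_k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We need a tail bound that is uniform in $k$, like the one Heath-Brown and Michel \cite{HM} proved for modular forms. Let $F=F_1$ be as in (iv), let $4C\le k\le\LL^{1/3}$, and put $R=k/(4C)$. If $r(\chi)\ge k$, then Schwarz's lemma gives
\[
|F(R)|\le2^{-k}\max_{|z|=2R}|F(z)|.
\]
By Cauchy's formula on $|z|=4R$, this maximum has mean square $O(e^{k})$. Either $|F(R)|\ge1/2$ or $|F(R)-1|\ge1/2$, so
\[
\PP(r(\chi)\ge k)\ll(e/4)^k+e^{-k/(8C)}.
\]
The usual zero count gives $r(\chi)\ll\LL$. Hence Theorem \ref{thm1} may be summed over $k$, and
\[
\limsup_{q\to\infty}\E\,r(\chi)\le\sum_{k\ge1}\frac1{C_k}
\le\frac12+\frac19+\frac2{125}+\frac2{1135}+\frac3{5900}+\sum_{k\ge8}2^{1-2k}<0.6295.
\]
Since $\zeta(1/2)\ne0$, the order of the Dedekind zeta function is $\sum^*r(\chi)$.
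\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\psi_1=\psi$ and $\psi_2$ trivial. Choose weights with $w_j(0)=1$ that are nearly linear on $[0,1/2-\lambda]$ and $[0,1/2]$ respectively, so that $\int_0^\infty (w_j')^2$ is as close as we wish to $2/(1-2\lambda)$ and $2$. Put $X_j=\re F_j(0)$. By (i)--(iii) and \eqref{real},
\[
\E X_j=1+o(1),\qquad \E X_1X_2=1+o(1),\qquad\E(X_1-X_2)^2\le2v+\eps+o(1),
\]
where $2v=1+(1+\lambda)/(1-2\lambda)$. We have $v<2$ because $\lambda<2/7$.

For $0<a<b$,
\[
X_1+X_2\le a+(b-a)\mathbf 1_{X_1X_2\ne0}+\frac{(X_1-X_2)^2}{4a}+\frac{X_1X_2}b.
\]
This follows from $t\le c+t^2/(4c)$ with $t=X_1+X_2$, on taking $c=a$ if $X_1X_2=0$ and $c=b$ otherwise. We average it with $a=(2+v)/4$ and $b=(2+v)/(2-v)$, for which $v/(2a)+1/b=1$. The result is
\[
\PP(X_1X_2\ne0)\ge\frac{1-a}{b-a}-O(\eps)-o(1).
\]
Finally,
\[
\frac{1-a}{b-a}=\Big(\frac{2-v}{2+v}\Big)^2=\Big(\frac{2-7\lambda}{6-9\lambda}\Big)^2.\qedhere
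\]
\end{proof}

\section{Proof of Proposition \ref{main}: preparations}

Let $D_j$ be the conductor of $\psi_j$. By admissibility there is a fixed $0<\delta<1/4$ such that
\begin{equation}\label{length}
w_j[m]=0\qquad\text{for }m>q^{1/2-2\delta}/D_j.
\end{equation}
We assume $|z_j|\le2\LL^{1/3}$ and write
\[
\alpha=z_1/\LL,\qquad\beta=z_2/\LL,\qquad z=z_1+z_2,\qquad\gamma=z/\LL.
\]
Then $n^{\pm\alpha},n^{\pm\beta}\ll q^\eps$ for $n\le q^{O(1)}$.

The P\'olya-Vinogradov inequality gives
\[
L(\tfrac12+\alpha,\chi\psi_1)=\sum_{a\le q^{5/4}D_1}\frac{\chi\psi_1(a)}{a^{1/2+\alpha}}+O(q^{-1/8+\eps}).
\]
The mollifier has mean square $O(q^\eps)$, and its product with this sum has length at most $q^{7/4}$. So \eqref{first} follows from Lemma \ref{ortho}.

For $\E F_1F_2^*$ we use Lemma \ref{afe} with $\xi_1=\chi\psi_1$, $\xi_2=\overline{\chi\psi_2}$ and $Y=N=q\sqrt{D_1D_2}/\pi$. Let $m,n$ be the variables in the two mollifiers. By \eqref{length}, only the terms with $abmn\le q^{2-3\delta}$ matter, and Lemma \ref{ortho} leaves the diagonal.

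\subsection{Equal twists}
Let $\psi_1=\psi_2$ have conductor $D$, and suppose $|z|\ge1$. The product of the root numbers is $1$. As in \cite{BM}, take $G(s)=1-4s^2/\gamma^2$, whose coefficients are $O(\LL^2)$.

The diagonals of the two sums are $am=bn=t[m,n]$ and $an=bm=t[m,n]$, with all variables coprime to $D$. In both, $ab/N=t^2x$ with $x=mn/((m,n)^2N)\ll q^{-4\delta}$. Moving the contour to $\re s=-1/3$ gives
\[
\sum_{(t,D)=1}\frac{V_\pm(t^2x)}{t^{1\pm\gamma}}=g_\pm(0)\zeta_D(1\pm\gamma)+O(q^\eps x^{1/3}),
\]
since $G$ cancels the pole of $\zeta_D(1\pm\gamma+2s)$. Therefore
\begin{equation}\label{herm}
\E F_1(z_1)F_2^*(z_2)=S_1+g_-(0)N^{-\gamma}S_2+O(q^{-\eta}),
\end{equation}
where
\begin{align*}
S_1&=\zeta_D(1+\gamma)\sum_{(mn,D)=1}\frac{\mu(m)\mu(n)w_1[m]w_2[n]}{[m,n]^{1+\gamma}},\\
S_2&=\zeta_D(1-\gamma)\sum_{(mn,D)=1}\frac{\mu(m)\mu(n)w_1[m]w_2[n]}{[m,n](m,n)^{\gamma}}.
\end{align*}

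\subsection{Distinct twists}
In the situation of (iii), take $G=1$. By \eqref{root}, the product of the root numbers is $c\chi(D)$ with a constant $|c|=1$. The first diagonal is again $am=bn$. The second is $Dbm=an$ with $(a,D)=1$, which forces $D\mid n$; there we replace $n$ by $Dn$.

The sums over $t$ now carry $\psi(t)$ and $\bar\psi(t)$. By the convexity bound, the same contour shift has error $O(q^\eps(Dx)^{1/3})$, and $Dx\ll q^{-4\delta}$. Hence
\begin{equation}\label{mixed}
\E F_1(0)F_2^*(0)=S_3+c\mu(D)D^{-1/2}S_4+O(q^{-\eta}),
\end{equation}
where
\begin{align*}
S_3&=L(1,\psi)\sum_{m,n}\frac{\mu(m)\mu(n)\psi([m,n])w_1[m]w_2[n]}{[m,n]},\\
S_4&=L(1,\bar\psi)\sum_{(mn,D)=1}\frac{\mu(m)\mu(n)\psi((m,n))w_1[m]w_2[Dn]}{[m,n]}.
\end{align*}

\section{The diagonal}

The sums $S_j$ are of Selberg sieve type, and we evaluate them by the Fourier method used in \cite{Po}. For $\sigma\ge1$,
\begin{equation}\label{laplace}
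w(x)=\frac1{2\pi i}\int_{(\sigma)}\widetilde w(u)e^{-ux}\,du,\qquad\widetilde w(u)=\int_{\mathbb R} w(x)e^{ux}\,dx\ll_Ae^\sigma|u|^{-A}.
\end{equation}
We insert this for $w_1$ and $w_2$, with variables $u$ and $v$. The sums over $m,n$ become Euler products
\begin{equation}\label{euler}
\prod_p\Big(1-\frac{\omega(p)}{p^{1+u_1/\LL}}-\frac{\omega(p)}{p^{1+u_2/\LL}}+\frac{\omega'(p)}{p^{1+u_3/\LL}}\Big)
=\frac{\mathcal A\,L(1+u_3/\LL,\omega')}{L(1+u_1/\LL,\omega)L(1+u_2/\LL,\omega)}.
\end{equation}
With $\psi_0$ the principal character modulo $D$, the parameters are as follows.
\[
\begin{array}{c|ccccc}
&\omega&\omega'&u_1&u_2&u_3\\\hline
S_1&\psi_0&\psi_0&z+u&z+v&z+u+v\\
S_2&\psi_0&\psi_0&u&v&z+u+v\\
S_3&\psi&\psi&u&v&u+v\\
S_4&\psi_0&\psi&u&v&u+v
\end{array}
\]
We choose $\sigma$ so that $\re u_j\ge1$. The factor $\mathcal A$ is a product of terms $1+O(p^{-2})$, so it is bounded. If $\omega=\omega'$, each term equals $1$ at $u_1=u_2=u_3=0$, so $\mathcal A=1+o(1)$ for bounded $u_j$.

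\begin{proof}[Proof of \textup{(ii)}]
Fix $R\ge1$. By the maximum principle it is enough to treat $|z_1|=R+1$ and $|z_2|\le R$, where $1\le|z|\le2R+1$. Take $\sigma=2R+2$. The bounds \eqref{dom} and \eqref{laplace} allow us to use \eqref{asym} under the integrals. The factors $\phi(D)\LL/D$ cancel, and \eqref{herm} becomes
\[
\frac1{(2\pi i)^2}\iint\widetilde w_1(u)\widetilde w_2(v)\frac{(z+u)(z+v)-e^{-\kappa z}uv}{z(z+u+v)}\,du\,dv+o(1).
\]
The fraction equals
\[
1+uv\int_0^\kappa e^{-zy}\,dy\int_0^\infty e^{-(z+u+v)x}\,dx,
\]
and (ii) follows from \eqref{laplace}.
\end{proof}

\begin{proof}[Proof of \textup{(iii)}]
Take $\sigma=1$. The same argument gives $S_3=w_1(0)w_2(0)+o(1)$. Since $L(s,\psi)\ll\log D$ for real $s\ge1$, the bound \eqref{dom} gives
\[
S_4\ll\Big(\frac{D\log D}{\phi(D)\LL}\Big)^2.
\]
Thus $D^{-1/2}S_4\ll\LL^{-2}$, and we conclude by \eqref{mixed}.
\end{proof}

\begin{proof}[Proof of \textup{(iv)}]
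Take $D=1$ and $w_2=w_1$. With $z_1,z_2,\sigma$ as in the proof of (ii), but now $R\le\LL^{1/3}$, the bounds \eqref{dom} and \eqref{laplace} show that \eqref{herm} is $O(e^{CR})$. The maximum principle gives the first claim.

For the second, take $z_1=z_2=R$. We may use $\sigma=1$ in $S_2$, which gives $S_2\ll1$, while $N^{-\gamma}\ll e^{-2R}$. Also
\[
S_1=\sum_{n\ge1}\frac1{n^{1+\gamma}}\Big(\sum_{m\mid n}\mu(m)w_1[m]\Big)^2.
\]
The term $n=1$ equals $1$, and the terms $1<n\le q^{1/4}$ vanish. At $\gamma=1/\LL$ the series is $O(1)$ by \eqref{euler}. Comparing term by term gives $S_1=1+O(e^{-R/2})$ at $\gamma=2R/\LL$. The claim now follows from \eqref{herm} and \eqref{first}.
\end{proof}

\section{Bilinear forms with Kloosterman sums}

In this section we prove Theorem \ref{thm3}. Let $K$ be the operator on $L^2(\F_q^\times)$, with counting measure, whose matrix is
\[
K(n,m)=q^{-1}S(1,cn\overline m;q).
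\]
The characters $\chi$ are eigenvectors, with eigenvalues $\chi(c)\tau(\bar\chi)^2/q$, so $\|K\|\le1$. Let $U_h$ be multiplication by $e(hx/q)$, and put $V_g=K^*U_gK$. For $\ell\ge2$ and $\mathbf h,\mathbf g\in\F_q^\ell$, define
\[
t(\mathbf h,\mathbf g)=\tr(V_{g_\ell}U_{h_\ell}\cdots V_{g_1}U_{h_1}).
\]
Trivially $|t(\mathbf h,\mathbf g)|\le q$.

Indices are taken modulo $\ell$. An \emph{arc} is a set of between $1$ and $\ell-1$ consecutive indices. Call $i$ \emph{good} if $h_i\ne0$ and $\sum_{j\in J}g_j\ne0$ for every arc $J$ that starts at $i$ or ends at $i-1$.

\subsection{The trace of a word}

\begin{proposition}\label{word}
If two consecutive indices are good, then $t(\mathbf h,\mathbf g)\ll_\ell1$.
\end{proposition}

\begin{proof}
By cyclicity we may suppose that $1$ and $2$ are good. Rescaling $\mathbf g$, we may suppose that $c=1$. Opening the Kloosterman sums gives
\begin{equation}\label{toric}
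t(\mathbf h,\mathbf g)=q^{-2\ell}\sum_{m_i,n_i,a_i,b_i\in\F_q^\times}e(f/q),
\end{equation}
where
\[
f=\sum_{i=1}^\ell(h_im_i+g_in_i+a_i+A_i-b_i-B_i),\qquad A_i=\frac{n_i}{m_ia_i},\quad B_i=\frac{n_i}{m_{i+1}b_i}.
\]
We need square-root cancellation in these $4\ell$ variables. We apply Theorem \ref{crit} twice: first with $m_1$ as an extra parameter and $x_1=m_2$, and then with $x_1=m_1$. The parameters $(\mathbf h,\mathbf g)$ range over the open subscheme of $\mathbb A_{\mathbb Z}^{2\ell}$ on which $1$ and $2$ are good.

\emph{The condition over $\C$.} Fix complex parameters, on which implied constants may depend. The logarithmic derivatives of $f$ in $a_i,b_i,n_i$ are bounded when
\begin{equation}\label{e1}
A_i=a_i+O(1),\qquad B_i=b_i+O(1),\qquad B_i=A_i+g_in_i+O(1),
\end{equation}
and the one in $m_i$ is bounded when
\begin{equation}\label{e2}
A_i=B_{i-1}+h_im_i+O(1).
\end{equation}
We always have $n_i=m_ia_iA_i=m_{i+1}b_iB_i$.

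Suppose that \eqref{e1} and \eqref{e2} hold for all $i$ along a sequence of points with $m_1\to\infty$. Since $h_1\ne0$, on a subsequence we have $|A_1|\gg|m_1|$ or $|B_\ell|\gg|m_1|$. Reversing the cycle exchanges these two cases, and exchanges arcs starting at $1$ with arcs ending at $\ell$. So assume the first. Then $n_1\sim m_1A_1^2$, whence $n_1\to\infty$ and $A_1=o(n_1)$.

Put $G_j=g_1+\dots+g_j$. We claim that for $1\le j\le\ell$,
\begin{equation}\label{chain}
n_j=n_1+O(1),\qquad B_j=A_1+G_jn_1+O(1).
\end{equation}
This holds for $j=1$. If it holds for $j$ and $G_j\ne0$, then $|B_j|\asymp|n_1|$, so
\begin{equation}\label{small}
m_{j+1}=n_j/(b_jB_j)\ll1/|n_1|.
\end{equation}
For $j<\ell$ we do have $G_j\neq0$, and \eqref{e2} gives $A_{j+1}=B_j+O(1)$. Hence
\[
\frac{n_{j+1}}{n_j}=\frac{a_{j+1}A_{j+1}}{b_jB_j}=1+O(1/|n_1|),
\]
and \eqref{chain} follows for $j+1$. Now if $G_\ell\ne0$, then \eqref{small} gives $m_1\to0$. If $G_\ell=0$, then \eqref{chain} and \eqref{e2} give $h_1m_1=O(1)$. Both are contradictions. This verifies the condition for $x_1=m_1$.

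Next fix $m_1\neq0$, drop \eqref{e2} for $i=1$, and suppose that $m_2\to\infty$. On a subsequence we have $|A_2|\gg|m_2|$ or $|B_1|\gg|m_2|$. In the first case we run the same induction from the index $2$. All the sums $g_2+\dots+g_j$ with $2\le j\le\ell$ are nonzero, so we reach $m_{\ell+1}\to0$. In the second case $n_1\sim m_2B_1^2$ and $A_1\sim-g_1n_1$, so $m_1=n_1/(a_1A_1)\to0$. Both are impossible since $m_{\ell+1}=m_1$ is fixed. This verifies the condition for $x_1=m_2$.

\emph{The mean square condition.} The operators above can be defined over any finite field $\F$, with any nontrivial additive character $\theta$, and they remain contractions. For $g\ne0$, summing over $n$ and applying Weil's bound gives
\[
V_g(m',m)=\frac1{|\F|}\sum_{a\ne0,\,-1/(gm)}\theta\Big(a-\frac{ma}{m'(1+gma)}\Big)-\frac1{|\F|^2}\ll|\F|^{-1/2}.
\]
With $m_1,m_2$ fixed, the sum of $\theta(f)$ over the other variables is
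\[
|\F|^{2\ell}\,\theta(h_1m_1)\,V_{g_1}(m_2,m_1)\,T(m_1,m_2),
\]
where $T=V_{g_\ell}U_{h_\ell}\cdots V_{g_2}U_{h_2}$ is a contraction. The sum of its squared modulus over $m_2$ is therefore $O(|\F|^{4\ell-1})$. This is \eqref{meansq} with $d=4\ell-1$.

By Theorem \ref{crit}, in large characteristic the sum with only $m_1$ fixed is $O_\ell(|\F|^{(4\ell-1)/2})$, uniformly in $m_1$, $\F$ and $\theta$. This in turn gives \eqref{meansq} with $d=4\ell$ and $x_1=m_1$. A second application bounds the sum in \eqref{toric} by $O_\ell(q^{2\ell})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
We may suppose that $q$ is large and $\|\alpha\|_2=\|\beta\|_2=1$. Put
\[
\mathcal B=\sum_{m,n}\alpha_m\beta_nK(n,m),\qquad\ell=\lceil8/\delta\rceil,\qquad H=\lfloor q^{\delta/2}/10\rfloor.
\]
Let $\Pi$ be multiplication by the indicator function of $\mathcal I=[1,q^{1-\delta/2}]$, and let $\mathcal T=(\Pi K\Pi)^*(\Pi K\Pi)$.

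\emph{A lower bound for the trace.} For a prime $p\le q^{\delta/2}$, let $\alpha^{(p)}$ be the unit vector with entry $\alpha_m$ at $pm$. Define $\beta^{(p)}$ likewise. Both are supported in $\mathcal I$. Since $K(pn,pm)=K(n,m)$, the bilinear form takes the value $\mathcal B$ on this pair. Hence $\langle\mathcal T\alpha^{(p)},\alpha^{(p)}\rangle\ge|\mathcal B|^2$, and Jensen's inequality gives
\[
\langle\mathcal T^\ell\alpha^{(p)},\alpha^{(p)}\rangle\ge|\mathcal B|^{2\ell}.
\]
For every vector $v$,
\[
\sum_p|\langle\alpha^{(p)},v\rangle|^2\le\sum_p\sum_{n\in\mathcal I,\ p\mid n}|v(n)|^2\ll\LL\|v\|^2.
\]
Applying this to an orthonormal basis of eigenvectors of $\mathcal T$, we obtain
\begin{equation}\label{lower}
q^{\delta/2}|\mathcal B|^{2\ell}\ll_\delta\LL^2\tr\mathcal T^\ell.
\end{equation}

\emph{An upper bound for the trace.} Let $W$ be multiplication by
\[
\bigg|\frac1H\sum_{j=1}^He\Big(\frac{jx}q\Big)\bigg|^2=\sum_{|h|<H}\nu(h)e\Big(\frac{hx}q\Big),\qquad\nu(h)=\frac{H-|h|}{H^2}.
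\]
This function is at least $1/2$ on $\mathcal I$. So the singular values of $\Pi K\Pi$ are at most twice those of $W^{1/2}KW^{1/2}$, and
\[
\tr\mathcal T^\ell\le4^\ell\tr\big((K^*WKW)^\ell\big)=4^\ell\sum_{\mathbf h,\mathbf g}t(\mathbf h,\mathbf g)\prod_i\nu(h_i)\nu(g_i).
\]
We regard the $h_i$ and $g_i$ as independent random variables with law $\nu$.

If Proposition \ref{word} does not apply, then at least $\ell/2$ indices are not good. Say that a linear form $\sum(c_jg_j+d_jh_j)$ \emph{marks} $i$ if $d_i\ne0$ or $c_i\ne c_{i-1}$. Each index that is not good is marked by a vanishing form $h_i$ or $\sum_{j\in J}g_j$. Each such form marks at most two indices, and taking linear combinations marks no new index. So at least $\ell/4$ linearly independent forms of this kind vanish. Since $\nu\le1/H$, this has probability $O_\ell(H^{-\ell/4})$. Therefore
\[
\tr\mathcal T^\ell\ll_\delta1+qH^{-\ell/4}\ll_\delta1.
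\]
By \eqref{lower}, $\mathcal B\ll q^{-\delta/(4\ell)+\eps}$. As $\ell\le9/\delta$, the theorem follows. \qed

\section{The root number term}

It remains to prove \eqref{square}. Apply Lemma \ref{afe} with $\xi_j=\chi\psi_j$, $G=1$ and $Y=q^{1+2\delta}D_1D_2$, and multiply by the two mollifiers.

By \eqref{length}, the first sum may be truncated at $abmn\le q^{2-\delta}$. Lemma \ref{ortho} leaves only the term $a=b=m=n=1$, which is $w_1(0)w_2(0)+O(q^{-1/3})$.

The second sum may be truncated at $ab\le q^{1-\delta}$, because $N^2/Y=q^{1-2\delta}/\pi^2$. Group the variables as $u=mn$ and $v=ab$. By \eqref{root}, the contribution is
\begin{equation}\label{dual}
\frac1q\sum_{u,v\le q^{1-\delta}}x_uy_v\,\E\,\tau(\chi)^2\chi(D_1D_2u)\bar\chi(v),
\end{equation}
where $x_u\ll q^\eps u^{-1/2}$ and $y_v\ll q^\eps v^{-1/2}$ do not depend on $\chi$. For $q\nmid n$,
\[
\sum_{\chi(-1)=\pm1}\tau(\chi)^2\chi(n)=\frac{\phi(q)}2\big(S(1,\overline n;q)\pm S(1,-\overline n;q)\big),
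\]
where the even sum includes the principal character. That character has $\tau(\chi)^2=1$, so including it changes \eqref{dual} by $O(q^{-1+\eps})$. Theorem \ref{thm3} with $c=\pm\overline{D_1D_2}$ now bounds \eqref{dual} by $O(q^{-\delta^2/40+\eps})$. This completes the proof of Proposition \ref{main}. \qed

\appendix
\section{A criterion for square-root cancellation}

The following theorem passes from cancellation on the fibres of one coordinate to cancellation in the whole sum. Deducing such bounds from topology in characteristic zero follows Katz and Laumon \cite{KL}. The hypothesis on the gradient is modelled on the tameness condition of Broughton \cite{Br}.

\begin{theorem}\label{crit}
Let $S$ be an affine scheme of finite type over $\mathbb Z$, let $d\ge2$, and let $f\in\mathcal O(S)[x_1^{\pm1},\dots,x_d^{\pm1}]$. Put $\partial_i=x_i\,\partial/\partial x_i$. Suppose that for every $s\in S(\C)$, the coordinate $x_1$ is bounded on
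\[
\{x\in(\C^\times)^d:\ |\partial_if_s(x)|\le1\text{ for all }i\}.
\]
Then there is $C=C(S,f)$ with the following property. Let $\F_0$ be a finite field of characteristic greater than $C$, and let $s\in S(\F_0)$. Suppose that
\begin{equation}\label{meansq}
\sum_{x_1\in\F^\times}\bigg|\sum_{x_2,\dots,x_d\in\F^\times}\theta(f_s(x))\bigg|^2\ll|\F|^d
\end{equation}
uniformly over the finite extensions $\F$ of $\F_0$ and their nontrivial additive characters $\theta$. Then for every nontrivial additive character $\theta$ of $\F_0$,
\[
\bigg|\sum_{x\in(\F_0^\times)^d}\theta(f_s(x))\bigg|\le C|\F_0|^{d/2}.
\]
\end{theorem}

We use the following standard facts about mixed $\overline\Q_2$-perverse sheaves over $\F_0$, from \cite{De}, \cite[\S\S4.2, 5.1, 5.3, 5.4]{BBD}, \cite{KL} and \cite[Chapter 1]{K2}. We write $t_P$ for the trace function of $P$.

\begin{enumerate}
\item[(a)] A simple perverse sheaf $P$ is pure. If it has weight $w$, then ${}^pH^j(R\pi_!P)$ has weights at most $w+j$. Suppose $\pi$ is smooth and surjective, with geometrically connected curves as fibres. Then this sheaf vanishes for $j>1$, and it vanishes for $j=1$ unless $P\cong\pi^*Q[1]$ with $Q$ perverse.
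\item[(b)] The Fourier transform in one affine coordinate permutes the simple perverse sheaves and raises weights by one. The transform of $P$ is supported on the zero section exactly when $P$ is pulled back from the base.
\item[(c)] Let $P_i$ be non-isomorphic simple perverse sheaves of weight $w$, and let $n_i$ be nonzero integers. Then
\[
|\F|^{-w}\sum_x\Big|\sum_in_it_{P_i}(x)\Big|^2,
\]
summed over the $\F$-points, is bounded and does not tend to zero as $[\F:\F_0]\to\infty$.
\end{enumerate}

Fact (c) is a form of the orthogonality relations. Up to $o(1)$, the normalized inner product of $t_{P_i}$ and $t_{P_j}$ is the trace of Frobenius on the dual of the geometric $\operatorname{Hom}(P_i,P_j)$. Its mean over the degree $[\F:\F_0]$ is therefore zero for $i\ne j$ and positive for $i=j$.

\begin{proof}
Let $T=\mathbb G_m^d$, let $Y=\mathbb G_m\times\mathbb A^1$ have coordinates $(\mu,z)$, and put $\Phi=(x_1,f):T\to Y$. A \emph{horizontal line} in $Y$ is a set $z=c$.

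\emph{Step 1. For $s\in S(\C)$, every horizontal line has a point near which $\Phi$ is a trivial topological fibration.}

Fix $c$. The hypothesis implies that $f$ is not constant, so $T_c=T\setminus\{f=c\}$ is dense in $T$. By resolution of singularities, $\Phi|_{T_c}$ extends to a proper map $X\to Y$, where $X$ is smooth and $E=X\setminus T_c$ is a simple normal crossings divisor. By generic smoothness, above all but finitely many $\mu$ the function $x_1$ is a submersion on $X$ and on every intersection of components of $E$. Choose such a $\mu$, with $|\mu|$ greater than the bound for $x_1$ in the hypothesis.

Near a point of $X$ above $(\mu,c)$ there are analytic coordinates $(x_1,y_2,\dots,y_d)$ in which $E$ is a union of hyperplanes $y_j=0$. Each $x_i$ is a unit times a Laurent monomial in the $y_j$. Also $f-c$ is a unit times a nonconstant monomial, and we absorb this unit into one of the $y_j$. In these coordinates the vector field $v=\partial/\partial x_1$ satisfies $v(f)=0$, $v(x_1)=1$ and $v(x_i)/x_i=O(1)$. Since $v(f)=\sum_i(v(x_i)/x_i)\partial_if$, we obtain
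\begin{equation}\label{grad}
|\partial_1f|\ll\max_{i\ge2}|\partial_if|.
\end{equation}
By properness and continuity, \eqref{grad} holds on $\Phi^{-1}(\Omega)$ for a small neighbourhood $\Omega$ of $(\mu,c)$. By the choice of $\mu$ we also have $\max_{i\ge1}|\partial_if|>1$ there. Hence $\max_{i\ge2}|\partial_if|\gg1$.

It follows that the vector fields
\[
\xi=\frac{\sum_{i\ge2}\overline{\partial_if}\,\partial_i}{\sum_{i\ge2}|\partial_if|^2},\qquad\xi'=\partial_1-(\partial_1f)\,\xi
\]
have bounded coefficients on $\Phi^{-1}(\Omega)$. They lift $\partial/\partial z$ and $\mu\,\partial/\partial\mu$. Along the flow of any constant linear combination of them, each $\log x_i$ moves at bounded speed. So the flow exists as long as its image stays in $\Omega$. Lifting the radii of a small ball in the coordinates $(\log\mu,z)$ gives the trivialization.

\emph{Step 2. Passage to large characteristic.}

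We invert $2$ on $S$. The sheaves $R^j\Phi_!\F_2$ are constructible and commute with base change. Let $S'\subset S$ be irreducible and closed, with generic point of characteristic zero. Let $Z\subset Y\times S'$ be the closed set where the restriction of one of these sheaves is not locally constant. Embed the function field of $S'$ in $\C$. By Step 1 and the comparison theorem, the geometric generic fibre of $Z$ contains no horizontal line. By Chevalley's theorem the same holds over a dense open subset of $S'$.

By Noetherian induction, for every $s\in S$ of large enough characteristic, the sheaves $R^j\Phi_!\F_2$ are locally constant on an open subset of $Y_s$ that meets every horizontal line. By d\'evissage the sheaves $R^j\Phi_!\Q_2$ are lisse there.

The stalks of $R^j\Phi_!\Q_2$ and $R^jf_!\Q_2$ have dimension at most some $r=r(S,f)$. For large $p$ the group $\mathrm{GL}_r(\mathbb Z_2)$ has no nontrivial pro-$p$ subgroup. So in large characteristic these sheaves are tamely ramified on every curve.

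\emph{Step 3. Weights.}

Fix $s\in S(\F_0)$. In the Grothendieck group write
\[
[R\Phi_!\overline\Q_2]=\sum_in_i[P_i],
\]
with $n_i\ne0$ and with non-isomorphic simple perverse sheaves $P_i$ on $Y$. Call $P_i$ \emph{essential} if it is not pulled back from the $\mu$-line.

Take the Fourier transform in $z$, and restrict to nonzero frequencies. By (b), exactly the essential $P_i$ survive, and they remain simple and non-isomorphic. Summing \eqref{meansq} over $\theta$ shows that the resulting trace function has squared norm $O(|\F|^{d+1})$. By (b) and (c), every essential $P_i$ has weight at most $d$.

Let $\pi:Y\to\mathbb A^1$ be the projection to $z$, and suppose that $P_i\cong\pi^*Q[1]$. By Step 2, $Q$ is lisse on all of $\mathbb A^1$. Restricting to a general line $\mu=\mu_0$ shows that $Q$ is tame. So $Q$ is geometrically constant, and $P_i$ is not essential. By (a), for essential $P_i$ all perverse constituents of $R\pi_!P_i$ therefore have weight at most $d$. For the other $P_i$, the complex $R\pi_!P_i$ is geometrically constant.

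Thus every simple $Q$ with nonzero coefficient in $[Rf_!\overline\Q_2]=\sum_in_i[R\pi_!P_i]$ is geometrically constant or has weight at most $d$. By Step 2 it is also tame. Let $\mathcal L_\theta$ be the Artin-Schreier sheaf. The groups $H^j_c(\mathbb A^1_{\overline\F_0},Q\otimes\mathcal L_\theta)$ vanish for all $j$ if $Q$ is geometrically constant, and for $j\ne0$ if $Q$ is tame. By Deligne's theorem,
\begin{equation}\label{growth}
\sum_{x\in T(\F)}\theta\big(\operatorname{Tr}_{\F/\F_0}f_s(x)\big)\ll_{s,\theta}|\F|^{d/2}.
\end{equation}

The left side has the form $\sum_j\pm\omega_j^{[\F:\F_0]}$. By the uniform bound for sums of Betti numbers \cite[Theorem 12]{K1}, the number of terms is bounded in terms of $d$ and the monomials of $f$. After equal terms of opposite sign are cancelled, \eqref{growth} forces $|\omega_j|\le|\F_0|^{d/2}$ for every $j$. Taking $\F=\F_0$ proves the theorem.
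\end{proof}

\end{document}
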